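# On the sup-norm of Hecke–Maass forms on simple ball quotients

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1. Statement of the results

How large can a Laplace eigenfunction be? On a compact Riemannian manifold of dimension $d$, an $L^2$-normalized eigenfunction $\phi$ with eigenvalue $\lambda\ge1$ satisfies
$$\|\phi\|_\infty\ll\lambda^{(d-1)/4}.\tag{1.1}$$
The round sphere shows that this local bound is sharp. In negative curvature, P. Bérard [Be] gained a factor $\sqrt{\log\lambda}$.

On arithmetic manifolds one can hope to gain a power of $\lambda$, provided $\phi$ is also an eigenfunction of the Hecke operators. H. Iwaniec and P. Sarnak [IS] did so on hyperbolic surfaces, where they lowered the exponent by $1/24$.

Their amplification method has since been carried to larger groups. V. Blomer and A. Pohl [BP] treated $Sp_4$. R. Holowinsky, K. Nowland, G. Ricotta and E. Royer [HNRR] obtained an explicit exponent for $SL_3$, and V. Blomer and P. Maga [BM] treated $PGL_m$ for all $m$. The explicit form of the last result, due to N. Gillman [Gi], has a saving that decays faster than exponentially in $m$. See [BHMM] for recent work on non-spherical forms.

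We consider quotients of the complex hyperbolic space of complex dimension $n\ge2$, for which (1.1) reads $\|\phi\|_\infty\ll\lambda^{(2n-1)/4}$. Let $E/F$ be a CM extension of a totally real field. Let $\mathcal D$ be a central **division** algebra of degree $n+1$ over $E$, with an involution of the second kind, and let $G$ be its unitary group. We assume that $G$ has signature $(n,1)$ at one real place and is compact at the others. Then
$$X=G(F)\backslash G(\mathbb A)/K_\infty K_f$$
is a finite union of compact ball quotients, of the kind underlying the simple Shimura varieties of R. Kottwitz [Kt]. The field, the degree and the level are arbitrary. Our main result is a power saving that does not deteriorate with the dimension.

**Theorem A.** *Let $\phi$ be an $L^2$-normalized Hecke–Maass form on $X$ with eigenvalue $\lambda\ge1$. For every $\epsilon>0$,*
$$\|\phi\|_\infty\ll_{X,\epsilon}\lambda^{\frac{2n-1}{4}-\frac{2n-1}{16(n+2)}+\epsilon}.$$

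The saving is $3/64$ for $n=2$ and increases to $1/8$ as $n\to\infty$. No bound towards the Ramanujan conjecture is assumed. For almost all forms the saving can be doubled.

**Theorem B.** *For every $\epsilon>0$ there is $\delta>0$ with the following property. In any orthonormal basis of Hecke–Maass forms on $X$, all but $O(\Lambda^{n-\delta})$ of the $\asymp\Lambda^n$ forms with $1\le\lambda\le\Lambda$ satisfy*
$$\|\phi\|_\infty\ll_{X,\epsilon}\lambda^{\frac{n-1}{2}+\frac{5}{8(n+2)}+\epsilon}.$$

The method also applies with no differential equation at infinity. Let $B_r$ be the set of elements of $G(F\otimes\mathbb R)$ that move the origin of the ball by at most $r$.

**Theorem C.** *Let $\Phi$ be a continuous $L^2$-normalized Hecke eigenfunction on $G(F)\backslash G(\mathbb A)/K_f$. Uniformly in $\Phi$, in $x\in G(\mathbb A)$ and in $0<r\le1$,*
$$\int_{B_r}|\Phi(xg)|^2\,dg\ll_{X,\epsilon} r^{\frac{n}{n+2}-\epsilon}.$$

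For example, let $s$ be an $L^2$-normalized holomorphic Hecke eigensection of the $\kappa$-th power of the canonical bundle. The mean value inequality on balls of radius $\kappa^{-1/2}$ turns Theorem C into $\|s\|_\infty\ll\kappa^{n/2-n/(4n+8)+\epsilon}$. The local bound is $\kappa^{n/2}$.

The closest earlier result is that of S. Marshall [Ma1]. He proves an unspecified power saving for quasi-split real groups that are not isogenous to products of odd special unitary groups. This excludes $SU(n,1)$ for every $n\ge2$. He remarks that the hypothesis might be relaxed when there is no rational maximal compact subgroup, and he mentions division algebras of prime degree. We know of no published power saving on complex hyperbolic manifolds of dimension at least two.

Our results have definite limits. They do not cover the other arithmetic ball quotients, such as those attached to Hermitian forms over $E$, where the proof of our counting lemma breaks down. We do not obtain the exponent of Theorem B for every form, and we do not claim that any of our exponents is optimal.

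The proof has two ingredients besides the pre-trace formula.

The first is a count of Hecke returns. In a division algebra the difference of two distinct elements has non-zero reduced norm, so the product formula keeps them apart. Reduced norms were used in this spirit by L. Silberman and A. Venkatesh [SV] to confine returns to a subfield, which requires a very short amplifier. We use them instead in a packing argument, after a rescaling that resembles the disjointness of Ford horoballs.

The second is an amplifier whose length does not grow with the degree. It rests on the relation between $T_p^*T_p$ and the adjoint Hecke operator, which is the basis of the $GL(3)$ amplifier of [HRR] and [HNRR]. We apply it at small primes and raise the result to a high power. The diagonal terms are handled by recovering Satake parameters from consecutive Hecke eigenvalues, a standard device in density theorems (see [Bl]).

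### 1.2. Organization of the paper

Section 2 describes the group and a height on it. Section 3 sets up the pre-trace formula. Section 4 contains the Hecke relations and the amplifier, and Section 5 the archimedean test function. These are combined in Section 6. The counting lemma is proved in Section 7, and the three theorems follow in Section 8.

**Notations.** Throughout, $N=n+1$ and $f=[F:\mathbb Q]$. Implied constants may depend on $G$, on $K_f$, on $\epsilon$ and on an auxiliary integer $j$. They never depend on the eigenfunction or on the point $x$. The value of $\epsilon$ may change from line to line.

## 2. Background on the unitary group

Write $*$ for the involution, so that $G=\{g\in\mathcal D: g^*g=1\}$. This group is anisotropic over $F$, hence $G(F)\backslash G(\mathbb A)$ is compact. We write $\operatorname{Nrd}$ for the reduced norm of $\mathcal D$.

At each real place $v$ of $F$ we identify $\mathcal D\otimes_FF_v$ with $M_N(\mathbb C)$. We do so in such a way that
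$$G_\infty=G(F\otimes\mathbb R)=U(n,1)\times U(N)^{f-1},\qquad K_\infty=(U(n)\times U(1))\times U(N)^{f-1}.$$
Let $v_0$ be the place of the first factor. For
$$g=\begin{pmatrix}A&b\\ c&e\end{pmatrix}\in U(n,1),\qquad A\in M_n(\mathbb C),$$
define $\rho(g)\ge0$ by $|e|=\cosh\rho(g)$. This is the distance by which $g$ moves the origin, and $\|b\|=\|c\|=\sinh\rho(g)$. We extend $\rho$ to $G_\infty$ through the first factor, so that $B_r=\{\rho\le r\}$. With this metric, Laplace eigenvalues are written $\lambda=n^2+t^2$.

Fix a compact open subgroup $K_f=\prod K_v$ of $G(\mathbb A_f)$, of volume $1$. Suppose that a finite place $v$ splits as $w\bar w$ in $E$ and that $\mathcal D$ is split above $v$. Then we may identify
$$\mathcal D\otimes_FF_v=M_N(F_v)\times M_N(F_v),\qquad G(F_v)=\{(g,{}^tg^{-1})\}\simeq GL_N(F_v).\tag{2.1}$$
For all but finitely many split places this can be done with $K_v=GL_N(\mathcal O_v)$. Let $\mathcal P$ be the set of these places, let $q_v$ be the norm of $v$, and let $\varpi_v$ be a uniformizer. Put
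$$\mathcal P_L=\{v\in\mathcal P:L<q_v\le2L\},\qquad P=|\mathcal P_L|.$$
By the Chebotarev theorem, $P\asymp L/\log L$ for large $L$.

Let $G_{\mathcal P}$ be the group of $g\in G(\mathbb A_f)$ with $g_v\in K_v$ for all $v\notin\mathcal P$. For $v\in\mathcal P$ and
$$g_v\in K_v\operatorname{diag}(\varpi_v^{a_1},\dots,\varpi_v^{a_N})K_v,$$
set $d_v(g_v)=q_v^{|a_1|+\dots+|a_N|}$. The *height* of $g\in G_{\mathcal P}$ is $d(g)=\prod_v d_v(g_v)$.

The Hecke algebra $\mathcal H$ consists of the compactly supported bi-$K_f$-invariant functions on $G_{\mathcal P}$. It is commutative and stable under $\tau^*(g)=\overline{\tau(g^{-1})}$. A *Hecke eigenfunction* is a joint eigenfunction of $\mathcal H$. A *Hecke–Maass form* is a Hecke eigenfunction on $X$ that is also an eigenfunction of the Laplacian.

## 3. The pre-trace formula

Let $R$ denote right convolution on $L^2(G(F)\backslash G(\mathbb A)/K_f)$. This space has an orthonormal basis $(\Phi_i)$ of Hecke eigenfunctions, which can be chosen to contain any given orthonormal family of them. Write $R(\tau)\Phi_i=\hat\tau(i)\Phi_i$ for $\tau\in\mathcal H$.

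Let $k_0\in L^2(G_\infty)$ have compact support, and put $k=k_0*k_0^*$. For $x\in G(\mathbb A)$ we have $R(k_0)\Phi(x)=\langle\Phi,\Psi_x\rangle$, where
$$\Psi_x(y)=\sum_{\gamma\in G(F)}\overline{(k_0\otimes1_{K_f})(x^{-1}\gamma y)}.$$
Define a finite positive measure on the set of indices by
$$\nu_x(\{i\})=|R(k_0)\Phi_i(x)|^2.$$
We compute $\langle R(\tau)\Psi_x,\Psi_x\rangle$ by Parseval's identity and by unfolding. This gives the pre-trace formula
$$\int\hat\tau\,d\nu_x=\sum_{\gamma\in G(F)}k(x_\infty^{-1}\gamma x_\infty)\,\tau(x_f^{-1}\gamma x_f).\tag{3.1}$$

For $D\ge1$, let $\Gamma_x(D)$ be the set of $\gamma\in G(F)$ for which $x_f^{-1}\gamma x_f$ lies in $G_{\mathcal P}$ and has height at most $D$. All our geometric sides will be majorized by
$$\mathcal K_x(D)=\sum_{\gamma\in\Gamma_x(D)}\frac{|k(x_\infty^{-1}\gamma x_\infty)|}{d(x_f^{-1}\gamma x_f)^{n/2}}.$$
We call $\tau\in\mathcal H$ *$D$-admissible* if $|\tau(g)|\le4\,d(g)^{-n/2}$ everywhere and $\tau(g)=0$ when $d(g)>D$. For such $\tau$, formula (3.1) gives
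$$\Big|\int\hat\tau\,d\nu_x\Big|\le4\,\mathcal K_x(D).\tag{3.2}$$

## 4. The Hecke algebra

### 4.1. Linearization

Fix $v\in\mathcal P$ and write $q=q_v$. For $l\ge0$, let $T_v(l)$ be $q^{-ln/2}$ times the indicator function of the integral matrices whose determinant has valuation $l$. Put $T_v=T_v(1)$.

Each $\Phi_i$ has Satake parameters $\alpha_v=(\alpha_{v,1},\dots,\alpha_{v,N})$. The eigenvalue of $T_v(l)$ is the complete symmetric polynomial $h_l(\alpha_v)$; see [Mc, Chapter V, §4]. Let $\lambda_v=h_1(\alpha_v)$ and $\|\alpha_v\|=\max_a|\alpha_{v,a}|$. The centre acts unitarily, so $|\prod_a\alpha_{v,a}|=1$. Hence $\|\alpha_v\|\ge1$.

**Proposition 4.1.** *The function $T_v(l)^*T_v(l)$ is $q^{2l}$-admissible. Moreover*
$$T_v^*T_v=\kappa_v+q^{-n}\,1_{K_v\operatorname{diag}(\varpi_v,1,\dots,1,\varpi_v^{-1})K_v},\qquad\kappa_v=1+q^{-1}+\dots+q^{-n}.\tag{4.1}$$

*Proof.* The value of $T_v(l)^*T_v(l)$ at $g$ is zero unless $\det g$ is a unit. In that case it is $q^{-ln}$ times the number of lattices of index $q^l$ in $\mathcal O_v^N$ that lie in $\mathcal O_v^N\cap\mathcal O_v^Ng^{-1}$.

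This intersection has index $q^s$ in $\mathcal O_v^N$, where $d_v(g)=q^{2s}$. So the value vanishes when $s>l$. Otherwise we must count the sublattices of index $q^{l-s}$ in a lattice of rank $N$. Their number is the coefficient of $z^{l-s}$ in $\prod_{a=0}^n(1-q^az)^{-1}$, which is at most
$$q^{(l-s)n}\prod_{a\ge1}(1-q^{-a})^{-1}\le4q^{(l-s)n}.$$
The value is therefore at most $4q^{-sn}=4d_v(g)^{-n/2}$. For $l=1$, the cases $s=0$ and $s=1$ give (4.1). ∎

**Lemma 4.2.** *For every integer $m\ge1$, one has $\|\alpha_v\|^m\le2^n\max_{m\le l\le m+n}|h_l(\alpha_v)|$.*

*Proof.* Drop the index $v$ and suppose that $|\alpha_1|=\|\alpha\|$. Multiply the identity $\sum_lh_l(\alpha)z^l=\prod_a(1-\alpha_az)^{-1}$ by $\prod_{a\ge2}(1-\alpha_az)$ and compare coefficients. This gives
$$\alpha_1^{m+n}=\sum_{a=0}^n(-1)^ae_a(\alpha_2,\dots,\alpha_N)\,h_{m+n-a}(\alpha),$$
where $e_a$ is the elementary symmetric polynomial. Since $\|\alpha\|\ge1$, we have $|e_a(\alpha_2,\dots,\alpha_N)|\le\binom na\|\alpha\|^n$. The lemma follows. ∎

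### 4.2. The amplifier

We use two kinds of self-adjoint operators at $v$:

- *degree one:* $Y_v=cT_v+\bar cT_v^*$, with $|c|=1$;
- *degree two:* $Y_v=\kappa_v-T_v^*T_v$.

If $Y_v$ has degree $e$, then by the definition of $T_v$ and by (4.1),
$$Y_v\text{ is supported on }\{d_v=q_v^e\},\qquad|Y_v|\le d_v^{-n/2},\qquad|\hat Y_v|\ll\|\alpha_v\|^e.\tag{4.2}$$

**Lemma 4.3.** *For any Hecke eigenfunction $\Phi$ and any $v\in\mathcal P$, one of these operators has eigenvalue at least $1/2$ on $\Phi$.*

*Proof.* If $|\lambda_v|^2\ge1/2$, take degree one with $c\lambda_v=|\lambda_v|$. Otherwise take degree two and use $\kappa_v>1$. ∎

The amplifier will be an even power of $\sum_{v\in\mathcal P_L}Y_v$. The next inequality reduces it to products over distinct places and to powers at a single place.

**Lemma 4.4.** *Let $j\ge1$. There is a constant $C_j$ such that, for every finite family $y=(y_v)$ of real numbers,*
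$$\Big(\sum_vy_v\Big)^{2j}\le2\,(2j)!\,e_{2j}(y)+C_j\Big(\sum_vy_v^2\Big)^j.$$

*Proof.* Let $p_a=\sum_vy_v^a$, so that $|p_a|\le p_2^{a/2}$ for $a\ge2$. Newton's identities give
$$(2j)!\,e_{2j}(y)=p_1^{2j}+O_j\Big(\sum_{a=2}^{2j}|p_1|^{2j-a}p_2^{a/2}\Big).$$
If $|p_1|$ exceeds a large multiple of $p_2^{1/2}$, the error term is at most $p_1^{2j}/2$. Otherwise both $p_1^{2j}$ and $e_{2j}(y)$ are $O_j(p_2^j)$. ∎

## 5. The test function at infinity

Let $\varphi_t$ be the spherical function of $U(n,1)$ with eigenvalue $n^2+t^2$. We use three standard facts.

- An even entire function of exponential type $r$, rapidly decreasing on horizontal strips, is the spherical transform of a smooth bi-$K_\infty$-invariant function supported in $B_r$.
- The inversion formula holds with a Plancherel density $O((1+|t|)^{2n-1})$.
- For real $t$ and $\rho(g)\le1$, one has $|\varphi_t(g)|\ll(1+|t|\rho(g))^{-(2n-1)/2}$.

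The first two are in [Ko]. The third is the rank one case of [Ma2, Theorem 1.3].

Let $r_0>0$ be the small constant of Proposition 7.1 below. Fix an even function $h$ as above, of type $r_0/2$, that is non-negative on $\mathbb R$ and at least $1$ on $[-1,1]$. For $T\ge2$, let $k_0$ be the function with spherical transform
$$\hat k_0(t)=h(t-T)+h(t+T).$$

**Proposition 5.1.** *If $\phi$ is a Hecke–Maass form with $t\in[T-1,T+1]$, then $|R(k_0)\phi(x)|\ge|\phi(x)|$. The function $k=k_0*k_0^*$ is supported in $B_{r_0}$ and satisfies*
$$|k(g)|\ll T^{2n-1}\big(1+T\rho(g)\big)^{-(2n-1)/2}.$$

*Proof.* The first claim follows from $R(k_0)\phi=\hat k_0(t)\phi$. The support condition follows from the triangle inequality.

For the bound, apply the inversion formula to $\hat k_0^2$. For $t\ge0$ and $0\le\rho\le1$ we have
$$1+t\le(1+T)(1+|t-T|),\qquad(1+t\rho)^{-1}\le(1+|t-T|)(1+T\rho)^{-1}.$$
The rapid decay of $h$ absorbs the powers of $1+|t-T|$. ∎

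## 6. A first estimate in terms of the geometric side

In this section $k_0$ is any function allowed in Section 3.

**Proposition 6.1.**

(i) *If $v\in\mathcal P$, $m\ge1$ and $q_v^{2m+2n}\le D$, then $\int\|\alpha_v\|^{2m}\,d\nu_x\ll\mathcal K_x(D)$.*

(ii) *Let $e\in\{1,2\}$ and $j\ge1$. For each $v\in\mathcal P_L$, choose an operator $Y_v$ of degree at most $e$. If $(2L)^{2ej+2n}\le D$, then*
$$\int\Big(\sum_{v\in\mathcal P_L}\hat Y_v\Big)^{2j}d\nu_x\ll_jP^j\,\mathcal K_x(D).$$

*Proof.* (i) By Lemma 4.2, it is enough to bound $\int|h_l(\alpha_v)|^2\,d\nu_x$ for $l\le m+n$. This is done by Proposition 4.1 and (3.2).

(ii) Apply Lemma 4.4 to the real numbers $\hat Y_v(i)$ and integrate. The first term comes from the Hecke operator
$$\sum_{I\subset\mathcal P_L,\ |I|=2j}\ \prod_{v\in I}Y_v.$$
On the support of the summand indexed by $I$, one has $d_v>1$ exactly when $v\in I$. The summands therefore have disjoint supports. By (4.2) their sum is $(2L)^{2ej}$-admissible, so it contributes $O_j(\mathcal K_x(D))$.

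For the second term, Hölder's inequality, (4.2) and part (i) with $m=ej$ give
$$\int\Big(\sum_v\hat Y_v^2\Big)^jd\nu_x\ll_jP^{j-1}\sum_v\int\|\alpha_v\|^{2ej}\,d\nu_x\ll P^j\,\mathcal K_x(D).\qquad∎$$

**Corollary 6.2.** *For every $L^2$-normalized Hecke eigenfunction $\Phi$ and every $D\ge1$,*
$$|R(k_0)\Phi(x)|^2\ll_\epsilon D^{-1/4+\epsilon}\,\mathcal K_x(D).$$

*Proof.* For bounded $D$, take $\tau=1_{K_f}$ in (3.2). Otherwise put $2L=D^{1/(4j+2n)}$ and choose the $Y_v$ by Lemma 4.3. The eigenvalue of $\sum_vY_v$ on $\Phi$ is then at least $P/2$. Keeping only $\Phi$ in Proposition 6.1(ii), we get
$$|R(k_0)\Phi(x)|^2\ll_jP^{-j}\mathcal K_x(D)\ll_j(\log D)^j\,D^{-j/(4j+2n)}\,\mathcal K_x(D).$$
Now take $j$ large in terms of $\epsilon$. ∎

## 7. The counting lemma

Let
$$M(x;D,r)=\#\{\gamma\in\Gamma_x(D):\rho(x_\infty^{-1}\gamma x_\infty)\le r\}.$$

**Proposition 7.1.** *There is $r_0\in(0,1)$ such that, for all $x\in G(\mathbb A)$, $D\ge1$ and $0<r\le r_0$,*
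$$M(x;D,r)\ll D+D^{n+1}r^{2n}.$$
*The implied constant depends only on $n$ and $f$.*

The factor $r^{2n}$ is the order of the volume of $B_r$. So the bound saves the full volume as soon as $r\ge D^{-1/2}$.

### 7.1. A lower bound for determinants

**Lemma 7.2.** *If $\gamma_1\ne\gamma_2$ lie in $\Gamma_x(D)$, then*
$$\prod_{v\mid\infty}|\det(\gamma_{1,v}-\gamma_{2,v})|\ge D^{-1},$$
*where $|\cdot|$ is the usual modulus on $\mathbb C$.*

*Proof.* Since $\mathcal D$ is a division algebra, $\xi=\operatorname{Nrd}(\gamma_1-\gamma_2)$ is a non-zero element of $E$. Put $g_i=x_f^{-1}\gamma_ix_f$. Conjugation preserves reduced norms, so at the finite places we may compute $\xi$ from $g_1-g_2$.

Let $v\notin\mathcal P$ be finite. Then $g_{1,v}$ and $g_{2,v}$ lie in the compact group $K_v$. The $\mathcal O_v$-span of $K_v$ is a ring, and it is finitely generated as a module. Hence $g_{1,v}-g_{2,v}$ is integral, and $|\xi|_w\le1$ for $w\mid v$.

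Let $v\in\mathcal P$. If $g$ has Cartan exponents $a_1,\dots,a_N$, then all its minors have absolute value at most $q_v^{\sum\max(-a_l,0)}$. Those of ${}^tg^{-1}$ have absolute value at most $q_v^{\sum\max(a_l,0)}$. Now $\det(A-B)$ is a signed sum of products of a minor of $A$ and a minor of $B$, empty minors included. Applying this to both factors in (2.1) gives
$$|\xi|_w\,|\xi|_{\bar w}\le d_v(g_{1,v})\,d_v(g_{2,v}).$$

The product of $|\xi|_w$ over all finite $w$ is thus at most $D^2$. The normalized absolute value at a complex place is the square of the modulus, so the product formula gives the lemma. ∎

### 7.2. Rescaled Cayley coordinates

**Lemma 7.3.** *Let $r_0$ be small enough and $0<r\le r_0$. Then $B_r$ is a union of $O(r^{-2})$ sets $\mathcal C$, each carrying a map $Z:\mathcal C\to\operatorname{Lie}(G_\infty)$ such that $\|Z(g)\|\ll1$ and*
$$\prod_{v\mid\infty}|\det(g_{1,v}-g_{2,v})|\ll r^2\,\|Z(g_1)-Z(g_2)\|^{fN}\qquad(g_1,g_2\in\mathcal C).$$

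*Proof.* We begin with the place $v_0$. By the Cartan decomposition, an element of $U(n,1)$ with $\rho\le r$ has the form
$$g=\begin{pmatrix}u&0\\0&z\end{pmatrix}\begin{pmatrix}1+O(r^2)&O(r)\\O(r)&1+O(r^2)\end{pmatrix},\qquad u\in U(n),\ z\in U(1).$$
Fix a $\frac14$-net of $U(n)$ for the operator norm, and an $r^2$-net of $U(1)$. Sort the elements $g$ according to the nearest net points $u'$ and $z'$. There are $O(r^{-2})$ classes.

Within a class, multiply on the left by $\operatorname{diag}(u',z')^{-1}$. This does not change the modulus of the determinant of a difference. If $r_0$ is small, we may therefore assume that
$$g=\begin{pmatrix}A&b\\c&e\end{pmatrix},\qquad\|g-1\|\le\tfrac12,\qquad\|b\|,\|c\|\ll r,\qquad|e-1|\ll r^2.$$

The Cayley transform $W=(g-1)(g+1)^{-1}$ lies in $\mathfrak u(n,1)$. Put
$$\sigma=\operatorname{diag}(1,\dots,1,r),\qquad Z_{v_0}=\sigma^{-1}W\sigma^{-1}.$$
Since $\sigma$ is real and diagonal, $Z_{v_0}$ also lies in $\mathfrak u(n,1)$.

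To see that $Z_{v_0}$ is bounded, write it as $\big(\sigma^{-1}(g-1)\sigma^{-1}\big)\big(\sigma(g+1)\sigma^{-1}\big)^{-1}$, that is,
$$Z_{v_0}=\begin{pmatrix}A-1&b/r\\c/r&(e-1)/r^2\end{pmatrix}\begin{pmatrix}A+1&b/r\\rc&e+1\end{pmatrix}^{-1}.$$
Both displayed matrices are bounded. The one being inverted has determinant $\det(g+1)$, whose modulus is at least $1$. Hence $\|Z_{v_0}\|\ll1$.

For two elements of the class, the identity $W=1-2(g+1)^{-1}$ gives
$$g_1-g_2=\tfrac12(g_1+1)(W_1-W_2)(g_2+1).$$
Consequently
$$|\det(g_1-g_2)|\ll|\det(W_1-W_2)|=r^2\,|\det(Z_{v_0}(g_1)-Z_{v_0}(g_2))|\ll r^2\,\|Z_{v_0}(g_1)-Z_{v_0}(g_2)\|^N.$$

At each other real place $v$, use a $\frac12$-net of $U(N)$ and take $Z_v=W$, with no rescaling. This gives $O(1)$ classes and the same inequality without the factor $r^2$. The products of the local classes, with $Z=(Z_v)_v$, have the required properties. ∎

### 7.3. Proof of Proposition 7.1

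Fix one of the sets $\mathcal C$. Consider the $\gamma\in\Gamma_x(D)$ for which $g=x_\infty^{-1}\gamma x_\infty$ lies in $\mathcal C$. Determinants are invariant under conjugation. So for two distinct such elements, Lemmas 7.2 and 7.3 give
$$\|Z(g_1)-Z(g_2)\|\gg(Dr^2)^{-1/(fN)}.$$
The points $Z(g)$ lie in a bounded subset of a real vector space of dimension $fN^2$. Their number is therefore $O(1+(Dr^2)^N)$. Summing over $\mathcal C$, we obtain
$$M(x;D,r)\ll r^{-2}+D^{n+1}r^{2n}.$$

Put $r_1=r_0D^{-1/2}$. For $r\ge r_1$ this is the required bound. For $r<r_1$ we have $M(x;D,r)\le M(x;D,r_1)\ll D$. ∎

## 8. End of the proofs

### 8.1. Bounding $\mathcal K_x(D)$

**Proposition 8.1.** *Let $k_0$ be the function of Section 5, and let*
$$D=T^{(2n-1)/(n+2)}.\tag{8.1}$$
*Then $\mathcal K_x(D)\ll T^{2n-1}\log T$.*

*Proof.* Split the sum into dyadic ranges $d\asymp D'$ for the height and $\rho\asymp r$ for the distance, the smallest range being $\rho\le r_0/T$. By Propositions 5.1 and 7.1,
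$$\frac{\mathcal K_x(D)}{T^{2n-1}}\ll\sum_{D'}\sum_rD'^{-n/2}(Tr)^{-(2n-1)/2}\big(D'+D'^{\,n+1}r^{2n}\big).$$

Since $n\ge2$, the first term in the bracket contributes $O(\log T)$. The second is dominated by the largest values of $D'$ and $r$. It contributes $O(D^{(n+2)/2}T^{-(2n-1)/2})$, which is $O(1)$ by (8.1). ∎

### 8.2. Proof of Theorem A

For bounded $\lambda$ the claim follows from (1.1). Otherwise write $\lambda=n^2+T^2$ with $T\ge2$. Proposition 5.1, Corollary 6.2 and Proposition 8.1 give, uniformly in $x$,
$$|\phi(x)|^2\ll_\epsilon T^{2n-1+\epsilon}D^{-1/4}=T^{2n-1-\frac{2n-1}{4(n+2)}+\epsilon}.$$
Since $T\asymp\lambda^{1/2}$, this is Theorem A. ∎

### 8.3. Proof of Theorem B

Fix a large integer $j\ge2$ and a small $\eta\in(0,1/4)$. Let $T$ be large, keep $k_0$ and $D$ as in Proposition 8.1, and put $2L=D^{1/(2j+2n)}$. Call a member of the basis with $|t-T|\le1$ *ordinary* if
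$$\sum_{v\in\mathcal P_L}|\lambda_v|\ge PL^{-\eta}.$$

Let $\phi$ be ordinary. Take every $Y_v$ of degree one, with eigenvalue $2|\lambda_v|$ on $\phi$. Proposition 6.1(ii) with $e=1$ gives
$$|\phi(x)|^2\ll P^{-j}L^{2j\eta}\,\mathcal K_x(D)\ll T^{2n-1+\epsilon}D^{-1/2}=T^{2n-2+\frac5{2(n+2)}+\epsilon},$$
provided $j$ and $1/\eta$ are large in terms of $\epsilon$. This is the bound of Theorem B.

It remains to count the other forms. By Hölder's inequality,
$$\Big(\sum_v|\lambda_v|^2\Big)^3\le\Big(\sum_v|\lambda_v|\Big)^2\sum_v|\lambda_v|^4.$$
A form that is not ordinary therefore satisfies at least one of the inequalities
$$\sum_v\big(\kappa_v-|\lambda_v|^2\big)\ge\frac P2,\qquad\qquad\sum_v|\lambda_v|^4\ge\frac{PL^{2\eta}}8.$$

Note that $(2L)^{4+2n}\le D$. By Proposition 6.1(ii), used with $e=2$ and the second power, the first inequality holds on a set of $\nu_x$-measure $O(\mathcal K_x(D)/P)$. By Proposition 6.1(i) with $m=2$, the second holds on a set of measure $O(\mathcal K_x(D)L^{-2\eta})$. Hence
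$$\sum_{\substack{|t-T|\le1\\ \phi\text{ not ordinary}}}|\phi(x)|^2\ll T^{2n-1}L^{-2\eta}\log T.$$

Integrating over $X$ shows that there are $O(T^{2n-1-2\delta})$ such forms, for some $\delta\in(0,1)$. We conclude by summing over the integers $T\le\Lambda^{1/2}$. ∎

### 8.4. Proof of Theorem C

We may assume $2r\le r_0$, since the integral is $O(1)$ in any case. Denote it by $\mu$, and take
$$k_0(g)=\overline{\Phi(xg)}\,1_{B_r}(g).$$
Then $R(k_0)\Phi(x)=\mu$. The function $k$ is supported in $B_{2r}$, and $|k|\le\|k_0\|_2^2=\mu$. Summing Proposition 7.1 over dyadic heights gives
$$\mathcal K_x(D)\ll\mu\,\big(\log2D+D^{(n+2)/2}r^{2n}\big).$$

Choose $D=r^{-4n/(n+2)}$. Corollary 6.2 yields $\mu^2\ll\mu\,D^{-1/4+\epsilon}$, and so $\mu\ll r^{n/(n+2)-\epsilon}$. ∎

## References

[Be] P. Bérard, *On the wave equation on a compact Riemannian manifold without conjugate points*, Math. Z. 155 (1977), 249–276.

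[Bl] V. Blomer, *Density theorems for GL(n)*, Invent. Math. 232 (2023).

[BHMM] V. Blomer, G. Harcos, P. Maga, D. Milićević, *The non-spherical sup-norm problem for GL(n) and generalized spherical functions*, arXiv:2609.19121.

[BM] V. Blomer, P. Maga, *Subconvexity for sup-norms of cusp forms on PGL(n)*, Selecta Math. 22 (2016).

[BP] V. Blomer, A. Pohl, *The sup-norm problem on the Siegel modular space of rank two*, Amer. J. Math. 138 (2016).

[Gi] N. Gillman, *Explicit subconvexity savings for sup-norms of cusp forms on $PGL_n(\mathbb R)$*, arXiv:1904.12554.

[HNRR] R. Holowinsky, K. Nowland, G. Ricotta, E. Royer, *On the sup-norm of SL(3) Hecke–Maass cusp forms*, arXiv:1404.3622.

[HRR] R. Holowinsky, G. Ricotta, E. Royer, *The amplification method in the GL(3) Hecke algebra*, arXiv:1412.5022.

[IS] H. Iwaniec, P. Sarnak, *$L^\infty$ norms of eigenfunctions of arithmetic surfaces*, Ann. of Math. 141 (1995), 301–320.

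[Ko] T. Koornwinder, *Jacobi functions and analysis on noncompact semisimple Lie groups*, in *Special functions: group theoretical aspects and applications*, Reidel, 1984.

[Kt] R. Kottwitz, *On the $\lambda$-adic representations associated to some simple Shimura varieties*, Invent. Math. 108 (1992).

[Ma1] S. Marshall, *Upper bounds for Maass forms on semisimple groups*, arXiv:1405.7033.

[Ma2] S. Marshall, *$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions*, J. Eur. Math. Soc. 18 (2016).

[Mc] I. G. Macdonald, *Symmetric functions and Hall polynomials*, 2nd ed., Oxford University Press, 1995.

[SV] L. Silberman, A. Venkatesh, *Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras*, arXiv:1606.02267.
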